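\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath,esint,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fg}{\mathfrak{g}}

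\begin{document}

\title{The cost of mixing by incompressible flows\\ in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider divergence-free vector fields on $\T^d$, $d\geq 3$, whose flow mixes one half of the torus down to scale $\varepsilon$. We show that the $L^1$ norm of the gradient is at least $c|\log\varepsilon|^{\alpha}$ for every $\alpha<9d/(18d-4)$. In dimension three this allows any exponent below $27/50$. The exponent $1$ conjectured by Bressan is known to be too large, and the previous general bound on the mixing scale was a tower of exponentials. The estimate extends to vector fields of bounded variation and to mixing measured in $H^{-1}$.
\end{abstract}

\section{Introduction}

An incompressible flow creates small scales by deforming the fluid, so a bound on its gradient should limit how finely it can mix. Bressan \cite{Br} proposed to measure the effort spent by a vector field $b$ through
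\begin{equation*}
\mathcal{C}(b)=\int_0^1\!\!\int_{\T^d}|Db|\,dx\,dt ,
\end{equation*}
and conjectured that mixing one half of the torus down to scale $\varepsilon$ requires $\mathcal{C}(b)\geq c|\log\varepsilon|$.

In \cite{CDL}, Crippa and De Lellis prove this inequality with the $L^p$ norm of $Db$, $p>1$, in place of the $L^1$ norm. It also holds for the Hardy norm \cite{HSSS}, and for fields which are shear flows at each time \cite{Co}. The conjecture itself is false: Bou-Rabee and Cooperman \cite{BC} reach scale $\varepsilon$ at a cost of order $|\log\varepsilon|/\log|\log\varepsilon|$, by letting one shear serve many scales at once. This raises the question of how much such sharing can save. Ambrosio's theorem \cite{Am} implies that the cost tends to infinity. Huysmans and Said \cite{HS} made this quantitative, and their bound on $1/\varepsilon$ is a tower of exponentials whose height grows with the cost.

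Our purpose is to replace the tower by a single exponential. For $d\geq3$ and every $\delta>0$ we prove
\begin{equation}
\log\frac1\varepsilon\leq C\left(1+\mathcal{C}(b)\right)^{2-\frac{4}{9d}+\delta}. \label{main}
\end{equation}
The least cost of mixing therefore lies between two powers of $|\log\varepsilon|$, both strictly larger than $1/2$. We do not determine the optimal power.

The proof charges each part of $|Db|$ to nearby particles of the set being mixed. There is then a long range of scales in which a region can be deformed only if such particles are supplied to it. In this range the deformation advances into undeformed fluid along a sharp front, and at most scales nearly all of it sits on the front. We show that the remainder is too weak to carry the particles there. A difficulty specific to $d\geq3$ is that the fluid may slide along the front in a direction which changes with time. A duality argument shows that, once fast oscillations are removed, this direction is constant while the front passes.

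We measure the oscillation of $Db/|Db|$ by a difference of total variations, and make it small by a choice of scales. This is taken from \cite{HS}, where it quantifies a step in \cite{Am}. Our reduction to a shear flow is a quantitative relative of Alberti's rank-one theorem \cite{Al}. Fast oscillations are absorbed into a change of variables, an elementary instance of a device used for stochastic and rough transport terms in \cite{Ku,CF}.

Section \ref{Prelim} contains the definitions and three general lemmas. The estimate (\ref{main}) is proved for smooth fields in Section \ref{Main}, and Section \ref{Appl} gives its consequences for $BV$ fields.

\section{Preliminaries\label{Prelim}}

Let $b$ be a smooth divergence-free vector field on $[0,1]\times\T^d$, where $\T^d=\mathbb{R}^d/\mathbb{Z}^d$, and let $\Phi_t$ be its flow. Points moving with the flow are called \emph{particles}. Those which start in $A=\{0\leq x_1<1/2\}$ are called \emph{black}. We use a weak notion of mixing, which is compared with the usual ones in Section \ref{Appl}.

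\begin{definition}
Let $0<\kappa<1/2$. A set $A'\subset\T^d$ is $(\varepsilon,\kappa)$-mixed if, for each $r\in[\varepsilon,1/10]$, the points $x$ with $|A'\cap B(x,r)|<\kappa|B(x,r)|$ form a set of measure at most $1/100$.
\end{definition}

The following result is needed only to pass from smooth fields to $BV$ fields.

\begin{theorem}[\cite{Am}, see also \cite{AC}]\label{Ambrosio}
Let $b\in L^1([0,1];BV(\T^d))$ be divergence-free. For every bounded initial datum, the equation $\partial_t\varrho+\operatorname{div}(b\varrho)=0$ has a unique bounded weak solution, and this solution conserves the $L^2$ norm.
\end{theorem}

We write $|M|$ for the Frobenius norm of a matrix, and $\theta B$ for the ball concentric with $B$ and $\theta$ times as large. Let $P$ be a matrix with $|P|=1$. The \emph{excess} of a smooth vector field $w$ with respect to $P$ is $e=|Dw|-P:Dw$. It satisfies
\begin{equation}
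\big|Dw-|Dw|P\big|^2=2|Dw|\,e. \label{square}
\end{equation}
Some row of $P$ has length at least $d^{-1/2}$. Let $n$ be this row, normalized, and let $u$ be the corresponding component of $w$. We may replace $(n,u)$ by $(-n,-u)$. By (\ref{square}), every unit vector $\xi$ with $\xi\cdot n>0$ satisfies
\begin{equation}
\partial_\xi u\geq c\,(\xi\cdot n)|Dw|-\frac{C\,e}{\xi\cdot n}. \label{mono}
\end{equation}

\begin{lemma}\label{Lcone}
Let $B$ be a ball of radius $s$.
\begin{enumerate}
\item[(i)] If $\theta<1$ and $q\in\theta B$, then, with $C$ depending on $\theta$,
\begin{equation*}
\Big|w(q)-\fint_Bw\Big|\leq Cs\fint_B|Dw|+C\int_B\frac{e(q')}{|q-q'|^{d-1}}\,dq'.
\end{equation*}
\item[(ii)] Let $B'$ be a ball of radius $s'\leq s/8$. Suppose that the centres of $B$ and $B'$ differ by at most $s/4$ in the direction $n$, and let $\Omega$ be the convex hull of $B\cup2B'$. Then, with $C$ depending on $\operatorname{diam}\Omega/s'$,
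\begin{equation*}
\int_{B'}|Dw|\leq C\int_B|Dw|+C\int_\Omega e.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $q-q^-$ and $q^+-q$ make acute angles with $n$, bounded away from $\pi/2$. Then (\ref{mono}) gives
\begin{equation*}
\int_{[q^-,q]\cup[q,q^+]}|Dw|\leq C\big(u(q^+)-u(q^-)\big)+C\int_{[q^-,q]\cup[q,q^+]}e.
\end{equation*}
For (i), note that the left side dominates $|w(q)-w(q^+)|$, and average over $q^\pm$ in the balls of radius $(1-\theta)s/4$ centred at $q\pm(1-\theta)sn/2$. For (ii), average over $q\in2B'$ and over $q^\pm$ in the balls of radius $s/8$ whose centres differ from that of $B$ by $\pm3sn/4$. In both cases Poincar\'e's inequality in $B$ bounds the differences of means.
\end{proof}

The next lemma says that few particles can enter a ball which is only slightly deformed. What matters is that the bound is superlinear in the excess.

\begin{lemma}\label{Lentry}
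Let $1<\beta<d/(d-1)$ and $\theta<1$. There are $c_0,C>0$ with the following property. Let $w$ and $P$ depend on time, and let $B_t$ be a ball of radius $s$ with centre $o(t)$, such that
\begin{equation}
\int\Big(\fint_{B_t}|Dw|+\frac1s\Big|\dot o-\fint_{B_t}w\Big|\Big)dt\leq c_0. \label{quiet}
\end{equation}
Let $(Y_p)$ be a family of curves of finite measure $m$, whose positions in $B_t$ have density at most $2$ at each time. Suppose that each curve runs inside $B_t$ from $\partial B_t$ to $\theta B_t$, during an interval on which $\int|\dot Y_p-w(Y_p)|\,dt\leq c_0s$. Then
\begin{equation*}
m\leq Cs^d\Big(\int\fint_{B_t}e\,dt\Big)^\beta .
\end{equation*}
\end{lemma}

\begin{proof}
Let $J_t(q)$ be the last integral in Lemma \ref{Lcone}(i), set equal to zero outside $B_t$. Apply that lemma in $\frac{1+\theta}2B_t$. If $c_0$ is small, each curve must have $\int J_t(Y_p)\,dt\geq cs$. Young's inequality gives $\|J_t\|_{L^\beta}\leq Cs^{1+d/\beta}\fint_{B_t}e$. Integrating over $p$ and using H\"older's inequality, we get $csm\leq Cm^{1-1/\beta}s^{1+d/\beta}\int\fint_{B_t}e\,dt$.
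\end{proof}

Our last lemma isolates the part of $Db$ which survives averaging in space and along trajectories. Let $|M|_*$ be the sum of the singular values of $M$, and put
\begin{equation*}
\|M\|=|M|+|M|_*=\max_{g\in\mathcal{K}}g:M,\qquad \mathcal{K}=\{g'+g'':|g'|\leq1,\ |g''|_{\mathrm{op}}\leq1\}.
\end{equation*}
Write $D_t=\partial_t+b\cdot\nabla$ and fix $N>0$. Let $\mathcal{H}_r$ be the set of Lipschitz matrix fields $h$ on $[0,1]\times\T^d$ with spatial Lipschitz constant at most $1/r$ and $\iint|D_th|\leq N$. Define
\begin{equation*}
\Lambda(r)=\sup\Big\{\iint g:Db\ :\ g\in\mathcal{H}_r\text{ with values in }\mathcal{K}\Big\}.
\end{equation*}
This function is nonincreasing, and $0\leq\Lambda\leq C\,\mathcal{C}(b)$.

\begin{lemma}\label{Ldual}
There are a matrix field $\nu_r$ with $|\nu_r|\leq|Db|$, and a positive measure $\mathfrak{f}_r$ of mass at most $Cr\Lambda(r)$, such that
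\begin{align}
\iint\big(\|\nu_r\|-h:\nu_r\big)&\leq\Lambda(r)-\iint h:Db &&\text{for all }h\in\mathcal{H}_r, \label{dual1}\\
\Big|\iint h:(Db-\nu_r)\Big|&\leq\int|\nabla h|\,d\mathfrak{f}_r+\frac{\Lambda(r)}N\iint|D_th| &&\text{for all }h\in C^1. \label{dual2}
\end{align}
\end{lemma}

\begin{proof}
Let $h\in\mathcal{H}_r$, and let $g$ be its pointwise projection onto $\mathcal{K}$. The projection is $1$-Lipschitz, so $g\in\mathcal{H}_r$, and
\begin{equation*}
\min_{|\nu|\leq|Db|}\iint\big(\|\nu\|+h:(Db-\nu)\big)=\iint\big(h:Db-|h-g|\,|Db|\big)\leq\Lambda(r).
\end{equation*}
The functional on the left is affine in $h$. It is convex and weakly lower semicontinuous in $\nu$, which ranges over a weakly compact convex subset of $L^2$. The minimax theorem \cite{Si} therefore gives one $\nu_r$ that works for all $h$, and this is (\ref{dual1}). Since $\mathcal{H}_r=-\mathcal{H}_r$, the left side of (\ref{dual2}) is at most $\Lambda(r)\max(r\|\nabla h\|_\infty,N^{-1}\|D_th\|_{L^1})$. The Hahn--Banach theorem in $C^0\times L^1$ now yields (\ref{dual2}).
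\end{proof}

\section{The cost of mixing\label{Main}}

Fix $d\geq3$, $\kappa\in(0,1/2)$ and $0<\delta<1/(100d)$. For a large number $K$ put
\begin{equation*}
E=K^{-1+\frac4{9d}-\delta},\qquad L=\big\lceil K^{\frac5{9d}}\big\rceil,\qquad\vartheta=K^{-\delta/10}.
\end{equation*}
We assume the following, and show that it is impossible when $K$ is large.

\begin{condition}\label{Cond}
The field $b$ is smooth and divergence-free, $\mathcal{C}(b)\leq K$, and $\Phi_1(A)$ is $(\varepsilon,\kappa)$-mixed with $\log(1/\varepsilon)\geq K/E$.
\end{condition}

Constants may depend on $d,\kappa,\delta$. We write $Y\lesssim Z$ if $Y\leq C(\log K)^CZ$, and $Y\ll Z$ if $Y\lesssim K^{-c}Z$ for some $c>0$. We fix $\beta<d/(d-1)$ so close to $d/(d-1)$ that
\begin{equation}
K(LE)^\beta\lesssim K^{-\delta},\qquad\frac9{20}(\beta-1)>\frac{4\beta}{9d}. \label{beta}
\end{equation}
Three further parameters $N\leq R'\leq\Pi$ are large powers of $K$, whose exponents depend only on $d$. They are specified in Subsection \ref{Savg}.

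We shall often choose a point at which finitely many nonnegative functions are all $\lesssim$ their means. By Markov's inequality this can be done inside any set of relative measure $\gtrsim1$. When lengths are rescaled, sets of particles are measured in the new units.

\subsection{Choice of a range of scales}

Put $r_k=\Pi^{-2k}$ and $s_j=r_{jL}$, and let $j_*$ be the largest index with $s_{j_*}\geq\varepsilon$. Then $j_*\gtrsim K/(LE)$. Let $b_{j_*+1}=b$, and let $b_j$ be the average of $b_{j+1}$ over balls of radius $s_j$.

We first charge $|Db|$ to black particles. Divide $[0,1]$ into intervals on which no particle moves more than $s_{j_*}$, and divide $\T^d$ into cubes of diameter at most $s_{j_*}$. Go through the resulting space-time boxes $Q$ one by one, in order of time. For each $Q$, \emph{remove} the remaining black particles which lie, at the start of its interval, in a ball about the centre of its cube. The radius $\operatorname{rad}(Q)$ of the ball is the least one for which the removed particles have measure
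\begin{equation*}
\frac{\kappa}{200K}\iint_Q|Db|.
\end{equation*}
This is always possible, since at most $\kappa/200$ is removed in total.

Each of the nonnegative quantities
\begin{equation*}
\iint\big(|Db_{j+1}|-|Db_j|\big),\qquad\Lambda(s_{j+1})-\Lambda(s_j),\qquad\sum_{10s_{j+1}\leq\operatorname{rad}(Q)<10s_j}\iint_Q|Db|
\end{equation*}
has sum over $j$ at most $CK$. Fix $1\leq j<j_*$ for which all three are $\lesssim LE$, and call the boxes in the last sum \emph{intermediate}. Write $b^\flat=b_{j+1}=b*\chi^\flat$, where the kernel $\chi^\flat$ is supported in $B(0,2s_{j+1})$, and put
\begin{equation*}
\mu=|Db^\flat|,\qquad\nu^\flat=\nu_{s_{j+1}},\qquad r_-=\Pi^2s_{j+1}.
\end{equation*}
From now on $jL+2\leq k\leq(j+1)L-3$. For each $k$ choose $g_k\in\mathcal{H}_{r_k}$, with values in $\mathcal{K}$, such that $\iint g_k:Db\geq\Lambda(r_k)-E$. Define the nonnegative functions
\begin{equation*}
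e_k=\|\nu_{r_{k+1}}\|-g_k:\nu_{r_{k+1}},\qquad e_k'=\|\nu^\flat\|-g_k:\nu^\flat,
\end{equation*}
and the measure $\mathfrak{f}^k=\mathfrak{f}_{r_{k+1}}+\mathfrak{f}_{s_{j+1}}$. By (\ref{dual1}), $\sum_k\iint e_k\lesssim LE$ and $\iint e_k'\lesssim LE$.

Rescale lengths so that $s_j=10$, keeping the names of the rescaled objects. Let $o(t)$ solve $\dot o=\fint_{B(o,1)}b^\flat$. Let $P(t)$ be a unit matrix in the direction of $\fint_{B(o(t),10)}Db^\flat$, and let $e^\flat$ be the excess of $b^\flat$ with respect to $P(t)$. The mean of $e^\flat$ over this ball is $\fint_{B(o,10)}|Db_{j+1}|-|Db_j(o)|$.

The equation for $o$ preserves volume. We may therefore choose $o(0)$ so that three things hold. First, $B(o(0),10)$ contains no black particle. Second, the black particles which are never removed fill a fraction at least $\kappa/2$ of $B(o(1),1/2)$ at time $1$. Third, with all integrals taken over the tube $|q-o(t)|\leq10$, the intermediate boxes contribute $\lesssim LE$ to $\iint|Db|$, and
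\begin{equation}
\begin{gathered}
\iint|Db|\lesssim K,\qquad\iint\Big(e^\flat+\sum_ke_k\Big)\lesssim LE,\qquad\iint\sum_ke_k'\lesssim L^2E,\\
\iint\sum_k|D_tg_k|\lesssim LN,\qquad\iint\frac{|b-b^\flat|}{r_-}\lesssim\frac K{\Pi^2},\qquad\sum_k\int\frac{d\mathfrak{f}^k}{r_{k+1}}\lesssim LK.
\end{gathered}\label{totals}
\end{equation}
Everything below takes place in this tube.

Let $t_0$ be the end of the last time interval containing a box which meets the tube and has $\operatorname{rad}(Q)\geq100$. Put $t_0=0$ if there is none. Call a black particle \emph{live} if it has not been removed by time $t_0$. At time $t_0$ there is no live particle in $B(o,10)$. Every later box in the tube is either intermediate or charged to very close particles. Hence, for $t\geq t_0$ and $|q-o(t)|\leq9$,
\begin{equation}
|Db|+\mu\leq\fw+\int_{\text{live}}\fg_p\,dp,\qquad\iint\fw\lesssim LE,\qquad\iint\fg_p\leq CK, \label{charge}
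\end{equation}
where $\fg_p\geq0$ is supported within $20s_{j+1}$ of the trajectory $p(t)$. Explicitly, if $p$ is removed by a box $Q$ with $\operatorname{rad}(Q)<10s_{j+1}$, we normalize $|Db|1_Q$ to have integral $200K/\kappa$ and add its convolution with $\chi^\flat$. For other $p$ we take $\fg_p=0$.

To \emph{discard} a set of live particles means to stop calling them live and to add their contribution to $\fw$. This increases $\iint\fw$ by at most $CK$ times their measure. We discard at once those for which $\int|b-b^\flat|(p(t))\,dt\geq r_-/K$ inside the tube. By (\ref{totals}), the bounds in (\ref{charge}) are unaffected.

Call a moving ball $B\subset B(o,9)$ of radius $s\geq r_-$ \emph{quiet} on $[t_0,t']$ if (\ref{quiet}) holds there for $w=b^\flat$. For such a ball, Lemma \ref{Lentry} shows that the live particles which visit $\theta B$ have measure at most $Cs^d(\int\fint_Be^\flat)^\beta$. With (\ref{charge}) this gives
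\begin{equation}
\int_{t_0}^{t'}\!\!\fint_{\theta B}\mu\leq CK\Big(\int_{t_0}^{t'}\!\!\fint_Be^\flat\Big)^\beta+C\int_{t_0}^{t'}\!\!\fint_B\fw. \label{gap}
\end{equation}
Only finitely many values of $\theta$ will occur. In (\ref{gap}) and in Proposition \ref{Pfront}, $\fw$ always denotes the present function, before any further particles are discarded.

\subsection{The front}

We look for many particles at which deformation first appears on the smallest scale $r_-$.

Let $t_1$ be the first time at which $\int_{t_0}^{t_1}\int_{B(o,1)}\mu=C_1\vartheta$, where $C_1$ is a large constant. This time exists, for otherwise $B(o,1)$ would be quiet up to time $1$, and too few live particles would reach $B(o(1),1/2)$.

Put $\gamma=10^{-7}$ and $r_+=10^{-4}$. By (\ref{gap}) and (\ref{beta}),
\begin{equation}
\int_{t_0}^{t_1}\!\!\int_{B(o,1-\gamma)}\mu\lesssim K^{-\delta}\ll\vartheta. \label{core}
\end{equation}
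So there is a unit vector $\e$ with $\int_{t_0}^{t_1}\int_{B(o+\e,2\gamma)}\mu\geq cC_1\vartheta$. We regard $\e$ as pointing upwards, and write $q_\perp$ for the part of $q$ orthogonal to $\e$.

An \emph{observer} is a particle which lies in $B(o+(1+10\gamma)\e,\gamma)$ at time $t_0$. We label it by its position $a$ at that time, and write $a(t)$ for its trajectory. It carries the balls
\begin{equation*}
B_a(s)=B(a(t)-s\e,s/2)\quad(r_-\leq s\leq r_+),\qquad B_a^0=B(a(t),20r_-).
\end{equation*}
Let $T(a)$ be the first time at which $\int_{t_0}^t\fint\mu$ equals $\vartheta$ for one of these balls, or $t_1$ if this comes earlier. Define
\begin{equation*}
f(t,q)=\int_{B(o,10)}\frac{e^\flat(t,q')\,dq'}{|q-q'|^{d-1}\max(|q-q'|,r_-)},\qquad\text{so that}\quad\iint f\lesssim L^2E\ll\vartheta.
\end{equation*}
We retain only the observers along whose trajectories, while inside the tube,
\begin{equation}
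\int\Big(f+\frac{|b-b^\flat|}{r_-}\Big)dt\leq\vartheta,\qquad\int\sum_k|D_tg_k|\,dt\lesssim LN. \label{retain}
\end{equation}
By (\ref{totals}), these are at least half of all observers.

Apply Lemma \ref{Lcone}(i) in $B_a^0$ and in $B_a(s)$, and Poincar\'e's inequality along the overlapping balls $B_a(2^{-i}s)$. Since their radii decrease geometrically, we obtain functions $h_{a,s}$ with $\int_{t_0}^{T(a)}h_{a,s}\leq C\vartheta$ such that
\begin{equation}
\Big|\dot a-\fint_{B_a(s)}b^\flat\Big|\leq sh_{a,s},\qquad|\dot a-b^\flat(q)|\leq s\big(h_{a,s}+Cf(q)\big)\quad\text{for }q\in\tfrac23B_a(s). \label{rigid}
\end{equation}
Taking $s=r_+$, for which $B_a(s)\subset B(o,1)$, we see that $a(t)-o(t)$ moves by at most $C\vartheta$ before $T(a)$. In the same way, compare the overlapping balls $B_a(s)$ and $B_{a'}(s)$ for $s=100(|a-a'|+r_-)$. This gives
\begin{equation}
\int_{t_0}^{\min(T(a),T(a'))}|\dot a-\dot a'|\,dt\leq C\vartheta\,(|a-a'|+r_-). \label{bilip}
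\end{equation}

Let $\cT_s(a)=\{(t,q):t_0\leq t\leq T(a),\ |q-a(t)|\leq s\}$. For a positive measure $\mathfrak{m}$ and radii in $[r_-,r_+]$, these tubes have the following properties.
\begin{enumerate}
\item[(T1)] $\int\mathfrak{m}(\cT_s(a))\,da$ is at most $Cs^d$ times the mass of $\mathfrak{m}$.
\item[(T2)] If each $a$ in a set $\mathcal{S}$ has a tube with $\mathfrak{m}(\cT_{s(a)}(a))\geq\lambda s(a)^d$, then the union of these tubes has $\mathfrak{m}$-measure at least $c\lambda|\mathcal{S}|$.
\item[(T3)] If $|a-a'|\leq Cs$ and $T(a)\leq T(a')$, then $\cT_s(a)\subset\cT_{C's}(a')$.
\end{enumerate}
The first follows from incompressibility, and the third from (\ref{bilip}). For the second, note that $\cT_s(a)$ and $\cT_{s'}(a')$ are disjoint when $|a-a'|\geq3(s+s')$, and use Vitali's covering lemma.

\begin{proposition}\label{Pfront}
There is a compact set $\cA_0$ of observers, with $|\cA_0|\geq c$ and $T$ continuous on $\cA_0$, such that for all $a\in\cA_0$:
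\begin{enumerate}
\item[(i)] $\iint_{\cT_s(a)}|Db|\lesssim Ks^d$ and $\iint_{\cT_s(a)}(e^\flat+\fw)\lesssim LEs^d$ for $r_-\leq s\leq r_+$;
\item[(ii)] for $10r_-\leq s\leq r_+/10$, the live particles which visit $B_a(s)$ before $T(a)$ have measure $\lesssim K^{-1-\delta}s^d$;
\item[(iii)] $\int_{t_0}^{T(a)}\fint_{B_a^0}\mu\geq c\vartheta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $n(t)$ be the vector associated with $P(t)$, and call a time \emph{tilted} if $|n(t)_\perp|\geq1/10$. At such a time, every hyperplane normal to $n$ which meets $B(o+\e,10r_+)$ passes within $0.996$ of $o$. We apply Lemma \ref{Lcone}(ii) with balls $B\subset B(o,1)$ of radius $0.003$. It shows that the tilted times in $[t_0,t_1]$ contribute at most $C\vartheta$ to the integral of $\mu$ over $B(o+\e,10r_+)$.

By (T2), most retained observers therefore satisfy (i), and also have the property that the tilted times contribute at most $C\vartheta s^d$ to $\iint_{\cT_s(a)}\mu$, for all $s$. We take $\cA_0$ among these observers, using Lusin's theorem.

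Let $10r_-\leq s\leq r_+/10$. Cover $\frac32B_a(s)$ by balls of radius $s/100$ with centres in it. At a time which is not tilted, Lemma \ref{Lcone}(ii) compares each of them with the ball $B_a(s')$ whose centre has the same height. Adding the tilted times, we get
\begin{equation*}
\int_{t_0}^{T(a)}\!\!\fint_{\frac32B_a(s)}\mu\lesssim\vartheta.
\end{equation*}
By (\ref{rigid}), the ball $\frac32B_a(s)$ is quiet. Now (i) and (\ref{beta}) give (ii), and (\ref{gap}) gives $\int_{t_0}^{T(a)}\fint_{B_a(s)}\mu\lesssim K^{-\delta}$. The last bound also holds for $s\geq r_+/10$, by (\ref{core}).

On the other hand, $B_a(10\gamma)$ contains $B(o+\e,2\gamma)$. If $C_1$ is large, the threshold $\vartheta$ is therefore reached by time $t_1$. We have just seen that it can be reached only for $B_a^0$, or for $B_a(s)\subset B_a^0$ with $s\leq10r_-$. This proves (iii).
\end{proof}

\subsection{Choice of one scale and one observer}

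Divide the indices $k$ into $\lceil\log K\rceil^2$ consecutive segments of nearly equal length, and let $\bar r_i$ be the largest $r_k$ in the $i$-th segment. With a small constant $c_1>0$, put
\begin{equation*}
U_i(a)=c_1+\sup_{r_-\leq s\leq\bar r_i}s^{-d}\iint_{\cT_s(a)}|\nu^\flat|.
\end{equation*}
This is nonincreasing in $i$, and $c_1\leq U_i\lesssim K$ on $\cA_0$. Hence there are an index $i$, a number $c_1\leq U\lesssim K$ and a compact set $\cA\subset\cA_0$ with $|\cA|\gtrsim1$, on which
\begin{equation}
U\leq U_{i+1}\leq U_i\leq4U. \label{cap}
\end{equation}
Let $\cN_s=\bigcup_{a\in\cA}\cT_s(a)$. Group the labels into cubes of side $s$, and take in each cube a \emph{last} member of $\cA$, meaning one with the largest $T$. By (T3), $\iint_{\cN_s}|\nu^\flat|\leq CU$ whenever $Cs\leq\bar r_i$. So there is an index $k$ in the $i$-th segment, other than its first, with
\begin{equation}
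\iint_{\cN_{r_k}\setminus\cN_{r_{k+1}}}|\nu^\flat|\lesssim\frac UL,\qquad\iint e_k\lesssim E. \label{level}
\end{equation}
Fix this $k$.

Discard the live particles which visit $\frac34B_a(s)$ before $T(a)$, for some $a\in\cA$ and some $s\in[r_{k+1},r_k]$. To estimate their measure, let $s$ run through a geometric sequence with ratio close to $1$. Group the labels into cubes of side $cs$, and apply Proposition \ref{Pfront}(ii) to a last member of each cube. By (\ref{bilip}), the discarded particles have measure $\lesssim K^{-1-\delta}$. Thus (\ref{charge}) now holds with $\iint\fw\lesssim K^{-\delta}$.

Rescale lengths once more, so that $r_k=\Pi$ and $r_{k+1}=1/\Pi$. Put $X=K^{30}$ and $R=K^{33}$, and
\begin{equation*}
B_*=B(0,10^4X),\qquad\mathcal{Z}=\{q:|q_\perp|\leq10^4X,\ |q\cdot\e|\leq R\}.
\end{equation*}
Say that $a'\in\cA$ \emph{covers} $a\in\cA$ if
\begin{equation*}
10|(a'-a)_\perp|\leq(a'-a)\cdot\e,\qquad10^6X\leq|a'-a|\leq R'.
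\end{equation*}
Let $S(a)$ be the maximum of $\min(T(a),T(a'))$ over all $a'$ which cover $a$, and put $S(a)=t_0$ if there are none. By (\ref{bilip}) and the last discarding, there is no live particle in $a(t)+2B_*$ for $t_0\leq t\leq S(a)$.

At any time $t$, no member of $\cA(t)=\{a\in\cA:S(a)<t\leq T(a)\}$ covers another. It follows that
\begin{equation}
\text{a vertical cylinder of radius $CX$ and height $R'/2$ meets $\cA(t)$ in measure at most $C'X^d$.} \label{thin}
\end{equation}
By (\ref{bilip}), this is true of the positions at time $t$ as well as of the labels.

\begin{lemma}\label{Lobs}
There are $a_0\in\cA$ and $g\in\mathcal{K}$ such that, with $J=[S(a_0),T(a_0)]$:
\begin{enumerate}
\item[(i)] the set $\{a\in\cA:|a-a_0|\leq X/4,\ T(a)\leq T(a_0)\}$ has measure $\gtrsim X^d$;
\item[(ii)] over $a_0(t)+2B_*$, $t_0\leq t\leq T(a_0)$,
\begin{equation*}
\iint\fw\lesssim K^{-\delta}X^d,\qquad\iint(f+e_k')\lesssim L^2EX^d,\qquad\iint|\nu^\flat|1_{\cN_{r_{k+1}}^c}\lesssim\frac ULX^d;
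\end{equation*}
\item[(iii)] over $a_0(t)+2\mathcal{Z}$, $t\in J$, we have $\iint|\nu^\flat|\lesssim UX^d$ and $\iint e_k\lesssim EX^d$;
\item[(iv)] on $B(a_0(t),4R)$, $t\in J$, we have $|g_k-g|\lesssim LNX/R'+R'/\Pi$, and $\mathfrak{f}^k$ has mass $\lesssim LKR^d/\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), group the labels into cubes of diameter $X/4$. In each cube exclude the members with the smallest values of $T$, up to a sufficiently small fraction $\gtrsim1$ of its volume. At least half of $\cA$ remains.

The other bounds hold on average over $a_0\in\cA$. For (ii) and for $\mathfrak{f}^k$ this follows from (T1), (\ref{totals}) and (\ref{level}). For (iii) it follows from Fubini's theorem and (\ref{thin}).

For $g_k$, group the labels into cubes of diameter $R'/4$, and let $a^*$ be a last member of a cube. By (\ref{thin}), $\cA(t)$ occupies at most a fraction $CX/R'$ of the cube at each time. By (\ref{retain}), the variation of $g_k(t,a^*(t))$ over $[S(a),T(a)]$ is therefore $\lesssim LNX/R'$ on average over $a$. It remains to recall that $g_k$ is $1/\Pi$-Lipschitz in space.
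\end{proof}

\subsection{Removal of fast oscillations\label{Savg}}

We pass to the frame of $a_0$, in which the velocity is $w(t,q)=b(t,a_0(t)+q)-\dot a_0(t)$. Proposition \ref{Pfront}(i) and (\ref{rigid}) give
\begin{equation}
\iint_{J\times B(0,s)}|w|\lesssim Ks^{d+1}\qquad\text{for }X\leq s\leq4R. \label{speed}
\end{equation}
Put $\eta=K^{-10}$. Let $\chi_1$ be a smooth mollifier at scale $\eta^4$, and let $w_1=w*\chi^\flat*\chi_1$. Group the members of $\cA$ with labels in $a_0+2B_*$ into cubes of diameter $\eta/10$. Let $\cA_1$ consist of $a_0$ and a last member of each cube.

Divide $J$ into \emph{steps} so that the following hold:
\begin{itemize}
\item each time $T(a)\in J$, $a\in\cA_1$, is an endpoint of a step;
\item in a step before $T(a)$, the point $a(t)-a_0(t)$ moves by at most $\eta^4$, for each $a\in\cA_1$;
\item the integral of $\|w_1\|_{C^1(B(0,3R))}$ over a step is at most $\eta'$, a sufficiently small power of $K$.
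\end{itemize}
By (\ref{speed}) and (\ref{bilip}), $K^C$ steps suffice, with an exponent which does not depend on $N,R',\Pi$.

Let $\bar b$ be the field which equals, on each step, the time average of $w_1$ over that step. It is divergence-free. We have $D\bar b=\langle Db\rangle$, where $\langle\cdot\rangle$ denotes passage to the moving frame, convolution with $\chi^\flat*\chi_1$, and averaging over steps. Put
\begin{equation*}
\bar\mu=|D\bar b|,\qquad\bar e=\|D\bar b\|-g:D\bar b.
\end{equation*}
Write $g=g'+g''$ as in the definition of $\mathcal{K}$, and let $\bar P$ be a unit matrix in the direction of $g'$. The excess of $\bar b$ with respect to $\bar P$ is at most $2\bar e$.

Apply (\ref{dual2}) to the moving kernel, multiplied by smooth approximations of the indicator of a step. For both $\nu=\nu^\flat$ and $\nu=\nu_{r_{k+1}}$ we obtain
\begin{equation*}
\iint_{J\times B(0,2R)}|D\bar b-\langle\nu\rangle|\leq K^C\big(N^{-1}+\Pi^{-1}\big),
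\end{equation*}
again with an exponent independent of $N,R',\Pi$. We now choose $N$, then $R'$, then $\Pi$, so large that this integral, and the integral of $\langle|g_k-g|\,|Db|\rangle$ over the same set, are at most $K^{-100d}$. Up to errors with integrals of this order, convexity gives
\begin{equation}
\bar\mu\leq\langle|\nu^\flat|\rangle,\qquad\bar e\leq\langle e_k\rangle,\qquad\langle|\nu^\flat|\rangle\leq C\bar\mu+\langle e_k'\rangle. \label{compare}
\end{equation}

Particles do not follow $\bar b$, but they almost do after a change of variables. Let $\zeta(t,\cdot)=\int_{S(a_0)}^t(w_1-\bar b)$. This vanishes at the ends of the steps, so $\|\zeta\|_{C^1}\leq2\eta'$. If $q_p(t)=p(t)-a_0(t)$ and $Y_p=q_p-\zeta(t,q_p)$, then, while $q_p\in2B_*$,
\begin{equation*}
|\dot Y_p-\bar b(Y_p)|\leq|w-w_1|(q_p)+2\eta'|w|(q_p)+2\eta'\|D\bar b\|_{L^\infty(3B_*)}.
\end{equation*}
Discard the live particles for which the right side has time integral larger than $\eta^2$. Their measure is $\lesssim\eta^2KX^d$. The remaining curves $Y_p$ have density at most $2$ in $B_*$, and they follow $\bar b$ there with total error at most $\eta^2$. Averaging (\ref{charge}), we find on $J\times B_*$
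\begin{equation}
\bar\mu\leq\bar\fw+\int_{\text{live}}\bar\fg_p\,dp,\qquad\iint\bar\fg_p\leq CK, \label{charge2}
\end{equation}
where $\bar\fg_p$ is supported within $\eta/100$ of $Y_p(t)$.

The next proposition describes the front. The set $\cI$ is the undeformed region, $\cN$ is a thin neighbourhood of the observers, and $\omega$ is a softened indicator of $\cI$. Property (iii) says that deformation on the front forces the undeformed region to recede.

\begin{proposition}\label{Pmodel}
There are sets $\cI(t)$ and $\cN(t)$, a function $0\leq\omega\leq1$, a function $\bar f\geq0$ and a positive measure $\mathfrak{d}$ such that, in $J\times B_*$:
\begin{enumerate}
\item[(i)] $\cI(t)$ is the region below a $5$-Lipschitz graph over $\e^\perp$. It contains $B(-10^3X\e,10^2X)$, and it contains no $Y_p(t)$.
\item[(ii)] $\omega=0$ outside $\cI$. If $\omega(t,q)<1$, then $q+h\e\notin\cN(t)$ for all $h\geq30\eta$.
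\item[(iii)] $\partial_t\omega+\bar b\cdot\nabla\omega=\bar f-\mathfrak{d}$. For a space-time Borel set $\mathcal{S}$ with spatial $40\eta$-neighbourhood $\mathcal{S}'\subset J\times B_*$,
\begin{equation*}
\iint_{\mathcal{S}}\bar\mu1_{\cN\setminus\cI}\leq CU\mathfrak{d}(\mathcal{S}').
\end{equation*}
\end{enumerate}
Moreover $\iint_{J\times B(0,2X)}\bar\mu\gtrsim UX^d$, and
\begin{equation}
\begin{gathered}
\iint_{J\times\mathcal{Z}}\bar\mu\lesssim UX^d,\qquad\iint_{J\times\mathcal{Z}}\bar e\lesssim EX^d,\qquad\iint_{J\times B_*}\bar f\lesssim L^2EX^d,\\
\iint_{J\times B_*}\big(\bar\fw+\bar\mu1_\cI\big)\lesssim K^{-\delta}X^d,\qquad\iint_{J\times B_*}\bar\mu1_{\cN^c}\lesssim\frac ULX^d.
\end{gathered}\label{model}
\end{equation}
\end{proposition}

\begin{proof}
For $a\in\cA_1$, let $\bar a$ interpolate $a(t)-a_0(t)$ linearly on each step. Call $a$ \emph{active} while $t<T(a)$. For $q\cdot\e<0$ put
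\begin{equation*}
\Psi(q)=\frac{10|q_\perp|+2\eta}{-q\cdot\e},
\end{equation*}
and put $\Psi=\infty$ otherwise. Let $\cI(t)$ be the union of the cones $\{\Psi(q-\bar a)\leq2\}$, and $\cN(t)$ the union of the balls $B(\bar a,\eta)$, over the active $a$.

In the moving frame, the $\eta/50$-neighbourhood of any point of such a cone lies in a ball $\frac23B_a(s)$. Here $s$ can be taken from a fixed list of $C\log K$ values. These balls contain no live particles. This gives (i), and also $\bar\mu\leq\bar\fw$ on $\cI$. Averaging (\ref{rigid}), we get on the cone
\begin{equation}
|\bar b(q)-\dot{\bar a}|\leq|q-\bar a|\big(h_a(t)+f_1(t,q)\big),\qquad\int h_a\lesssim\vartheta,\qquad\iint f_1\lesssim L^2EX^d. \label{rigid2}
\end{equation}
We take $\bar f=Cf_1$. Outside $\cN(t)$, the averaging $\langle\cdot\rangle$ involves only points outside $\cN_{r_{k+1}}$. Hence (\ref{model}) follows from (\ref{compare}) and Lemma \ref{Lobs}.

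Next, define
\begin{equation*}
\Xi_a(t)=C\int_{S(a_0)}^th_a+\frac c{U\eta^d}\int_{S(a_0)}^t\int_{B(\bar a,10^5\eta)}\bar\mu,\qquad\omega_a=\min\Big(1,\big(2-\Psi(q-\bar a)-\Xi_a\big)_+\Big),
\end{equation*}
and let $\omega$ be the maximum of $\omega_a$ over the active $a$. By (\ref{cap}) and (\ref{compare}), $\Xi_a\leq1/2$ if $c$ is small. Thus $\omega_a=1$ wherever $\Psi(q-\bar a)\leq1/2$, which proves (ii). On the cone we have $|\nabla\Psi(q)|\leq12/|q\cdot\e|$. So (\ref{rigid2}) gives, wherever $0<\omega_a<1$,
\begin{equation}
\partial_t\omega_a+\bar b\cdot\nabla\omega_a\leq\bar f-\frac c{U\eta^d}\int_{B(\bar a,10^5\eta)}\bar\mu. \label{recede}
\end{equation}
Since $\omega$ jumps only downwards, $\mathfrak{d}=\bar f-\partial_t\omega-\bar b\cdot\nabla\omega$ is a positive measure.

Let $q\in\cN\setminus\cI$. Then $\omega(q)=0$ and $\omega(q-30\eta\e)=1$, and $\omega$ is $C/\eta$-Lipschitz. So $1/4\leq\omega\leq3/4$ on a ball of radius $c\eta$ within $31\eta$ of $q$. At a point of this ball, any $a$ attaining the maximum has $\Psi\leq7/4$. It must satisfy $|q-\bar a|\leq2\cdot10^4\eta$, since otherwise $\Psi(q-\bar a)\leq2$ and $q\in\cI$. By (\ref{recede}), the density of $\mathfrak{d}$ on this ball is at least $cU^{-1}\eta^{-d}\int_{B(q,\eta)}\bar\mu$. A covering by such balls $B(q,\eta)$ with bounded overlap proves (iii).

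It remains to prove the lower bound. We first show that $U>2c_1$. Otherwise, (\ref{cap}) and (\ref{compare}) give $\int_J\fint_{B(0,X)}\bar\mu\leq Cc_1$. If $c_1$ is small, this and (\ref{rigid2}) for $a_0$ imply (\ref{quiet}) for $\bar b$ and $B(0,X)$. By Lemma \ref{Lentry}, the curves $Y_p$ which visit $B(0,3X/4)$ have measure $\lesssim E^\beta X^d$. No live particle is there before $S(a_0)$, so (\ref{charge}) gives
\begin{equation*}
\int_{t_0}^{T(a_0)}\!\!\fint_{B(a_0(t),s)}\mu\lesssim K^{-\delta}
\end{equation*}
for $s=X/2$. A ball centred at $a_0(t)$ with this property is quiet, by Lemma \ref{Lcone}(i) and (\ref{retain}). Then (\ref{gap}) and Proposition \ref{Pfront}(i) give the same property for $s/2$, with constants that do not accumulate. Continuing down to $s\approx20r_-$, we contradict Proposition \ref{Pfront}(iii).

So $U>2c_1$. By (\ref{cap}), every $a\in\cA$ has a tube with $s\leq\bar r_{i+1}\leq r_{k+1}$ and $\iint_{\cT_s(a)}|\nu^\flat|\geq Us^d/3$. Now (T2) and Lemma \ref{Lobs}(i) give $\iint_{\cT_X(a_0)}|\nu^\flat|\gtrsim UX^d$. The times before $S(a_0)$ contribute only $\lesssim K^{-\delta}X^d$, because $|\nu^\flat|\leq|Db|\leq\fw$ there. The lower bound follows from the last inequality in (\ref{compare}).
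\end{proof}

\subsection{Reduction to a shear flow}

By (\ref{square}), the excess controls the deviation of $D\bar b$ from one direction only quadratically. For some entries we need linear control, and the norm $|\cdot|_*$ provides it.

\begin{proposition}\label{Pshear}
Let $H=\vartheta^{-1}X\sqrt{E/U}$, so that $X/K\lesssim H\ll X$. There are an interval $I\subset J$, a set $\cB\subset B(0,2X)$, a number $\cV\gtrsim K^{-5}X^d$, and orthonormal vectors $\mathbf{a},\mathbf{n}$ with $\mathbf{n}\cdot\e\geq c$, with the following properties. The bounds (\ref{model}) hold with $I$ and $\cV$ in place of $J$ and $X^d$. If $\cB^+$ is the $4H$-neighbourhood of $\cB$, and $e_*=|D\bar b|_*-\mathbf{a}\cdot D\bar b\,\mathbf{n}$, then
\begin{equation*}
\iint_{I\times\cB}\bar\mu=U\cV,\qquad\iint_{I\times\cB^+}e_*\lesssim\frac E\vartheta\cV.
\end{equation*}
\end{proposition}

\begin{proof}
Let $n$ and the component $u$ of $\bar b$ be associated with $\bar P$, and choose the sign so that $n\cdot\e\geq0$. We must have $n\cdot\e\geq1/100$. Otherwise Lemma \ref{Lcone}(ii) would apply with $B'=B(0,2X)$ and $B=B(-10^3X\e,10^2X)\subset\cI$, contradicting the lower bound in Proposition \ref{Pmodel}.

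We first confine the deformation to a flat band. Put $y=n\cdot q/(n\cdot\e)$ and $l_0=\lceil300X/H\rceil$, and consider the slabs
\begin{equation*}
\Sigma_l=\{|q_\perp|\leq3X,\ lH\leq y\leq(l+1)H\},\qquad|l|\leq l_0+2.
\end{equation*}
Fix a time, and write $u_{\mathcal{S}}$ for the mean of $u$ over $\mathcal{S}$. Suppose that $\mathcal{S}\subset\Sigma_l$ and $\mathcal{S}'\subset\Sigma_{l+2}$ have measure at least $c|\Sigma_l|$. Averaging (\ref{mono}) over the segments joining them, we obtain
\begin{equation}
X^{d-1}(u_{\mathcal{S}}-u_{\mathcal{S}'})\leq C\frac{X^2}{H^2}\int_{B_*}\bar e. \label{slabs}
\end{equation}
By (\ref{mono}) with $\xi=\e$, the integral of $\bar\mu$ over the slabs strictly between $\Sigma_l$ and a higher slab $\Sigma_{l'}$ is at most $CX^{d-1}(u_{\Sigma_{l'}}-u_{\Sigma_l})+C\int_{B_*}\bar e$.

Let $\omega_l$ be the mean of $\omega$ over $\Sigma_l$, taken with a fixed smooth weight rescaled to the slab. If $\omega_l\geq1/4$, then $\mathcal{S}=\Sigma_l\cap\cI$ has measure at least $c|\Sigma_l|$. We compare $\Sigma_{l-2}$ with $\mathcal{S}$ by (\ref{slabs}), move $\mathcal{S}$ vertically down inside $\cI$ into $\Sigma_{-l_0-2}$, and compare the result with $\Sigma_{-l_0}$. This shows that the integral of $\bar\mu$ between $\Sigma_{-l_0}$ and $\Sigma_{l-2}$ is at most
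\begin{equation}
C\int_{B_*}\Big(\bar\mu1_\cI+\bar\mu1_{\cN^c}+\frac{X^2}{H^2}\bar e\Big). \label{off}
\end{equation}
If $\omega_l\leq3/4$, we move the set $(\Sigma_l\cap\{\omega<1\})+H\e$ upwards instead. It stays outside $\cN$, so (\ref{off}) bounds the integral of $\bar\mu$ between $\Sigma_{l+3}$ and $\Sigma_{l_0}$. The integral of (\ref{off}) over $J$ is $\ll UX^d$.

By Proposition \ref{Pmodel}(iii) and (\ref{speed}), each $\omega_l$ has positive variation $\lesssim KX^2/H^2$ in time. The total variations of all the $\omega_l$ therefore add up to $\lesssim K^4$. Divide $J$ into at most $K^5$ intervals, inside each of which every $\omega_l$ oscillates by at most $1/4$. On such an interval, each $\omega_l$ is either always at least $1/4$ or always at most $3/4$. Let $l_1$ be the largest $l\in[-l_0,l_0]$ of the first kind, or $-l_0$ if there is none, and let
\begin{equation*}
\cB=B(0,2X)\cap\{|y-l_1H|\leq6H\}.
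\end{equation*}
The integral of $\bar\mu$ over $B(0,2X)\setminus\cB$ is bounded by (\ref{off}). Hence the numbers $\cV=U^{-1}\iint_{I\times\cB}\bar\mu$ have sum $\gtrsim X^d$ over the intervals $I$. By Markov's inequality, one of the intervals has $\cV\gtrsim K^{-5}X^d$ and satisfies (\ref{model}) with $\cV$ in place of $X^d$. Fix this interval.

We now show that the mean gradient in the band is almost of rank one. Let
\begin{equation*}
G(q)=H\varphi_1(y/H-l_1)\,\varphi_2(|q_\perp|/X)\,\varphi_2(4|q\cdot\e|/R).
\end{equation*}
Here $\varphi_1$ is smooth and nondecreasing, and $\varphi_1'$ has compact support and is at least $1$ on $[-10^3,10^3]$. The cutoff $\varphi_2\geq0$ equals $1$ on $[0,3]$ and vanishes beyond $4$. Then $\partial_\e G=\varpi+O(H/R)$, where $\varpi=\varphi_1'(y/H-l_1)\varphi_2(|q_\perp|/X)\geq1_{\cB^+}$. For unit vectors $\xi\perp n$ we have $|\partial_\xi G|\leq CH/X$.

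Below, integrals are taken over $I\times\mathcal{Z}$ and divided by $\cV$, and $O(\cdot)$ may contain powers of $\log K$. Put $M=\iint\varpi D\bar b$ and $m_0=\iint\varpi\bar\mu\geq U$. We use (\ref{square}) and the identity $\int\partial_\e G\,\partial_\xi\bar b=\int\partial_\xi G\,\partial_\e\bar b$. They give
\begin{equation*}
M\e=m_0\bar P\e+O\big(\sqrt{UE}\big),\qquad M\xi=\Big(\iint\partial_\xi G\,\bar\mu\Big)\bar P\e+O\Big(\frac HX\sqrt{UE}+\frac HRU\Big).
\end{equation*}
Here $|\bar P\e|\geq c$, the coefficient in brackets is $O(UH/X)$, and $\frac HX\sqrt{UE}=E/\vartheta$. Eliminating $\bar P\e$, we find $M=M\e\otimes n'+O(E/\vartheta)$, where $n'\cdot\e=1$ and $|n'|\leq C$. Since $M$ has trace zero, the component of $M\e$ along $n'$ is $O(E/\vartheta)$. Hence
\begin{equation*}
M=m_1\,\mathbf{a}\otimes\mathbf{n}+O(E/\vartheta),\qquad\mathbf{n}=n'/|n'|,\quad\mathbf{a}\perp\mathbf{n},\quad|\mathbf{a}|=1,\quad m_1\geq0.
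\end{equation*}
Finally, $|D\bar b|_*-g'':D\bar b\leq\bar e$ and $g'':\mathbf{a}\otimes\mathbf{n}\leq1$. Therefore
\begin{equation*}
\iint\varpi e_*\leq\iint\varpi\bar e+(g''-\mathbf{a}\otimes\mathbf{n}):M\lesssim E/\vartheta,
\end{equation*}
as required.
\end{proof}

\subsection{The supply of particles to the front}

Since $|D\bar b|\leq|D\bar b|_*$, the identity (\ref{square}) gives $|D\bar b-\bar\mu\,\mathbf{a}\otimes\mathbf{n}|^2\leq2\bar\mu e_*$. For unit vectors $\mathbf{a}'\perp\mathbf{a}$ and $\mathbf{n}'\perp\mathbf{n}$, the matrices $\mathbf{a}\otimes\mathbf{n}\pm\mathbf{a}'\otimes\mathbf{n}'$ have operator norm $1$. So we also have the linear bound $|\mathbf{a}'\cdot D\bar b\,\mathbf{n}'|\leq e_*$.

We use coordinates $q=(x,z,y)\in\mathbb{R}\times\mathbb{R}^{d-2}\times\mathbb{R}$ in the basis formed by $U\mathbf{a}$, an orthonormal basis of $\{\mathbf{a},\mathbf{n}\}^\perp$, and $\e$. Volumes, including $\cV$, are now measured in these coordinates. The distances $H$ and $K^2$ below still refer to the previous Euclidean norm. Let $u$ be the $x$-component of $\bar b$, and let $v\in\mathbb{R}^{d-1}$ collect the other components. With $\sigma=\bar\mu/U$ and $\fe=Ue_*$, we have
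\begin{equation}
c\sigma-\frac{C\fe}{U^2}\leq u_y,\qquad|u_y|\leq C\sigma,\qquad|u_x|+U|\nabla_zu|+|v_y|\leq C\sqrt{\sigma\fe},\qquad|v_x|+U|\nabla_zv|\leq C\fe. \label{entries}
\end{equation}
In particular, if $q'-q=(x,z,h)$ with $0<h\leq C$, $|z|\leq C$, $|x|\leq Cl$ and $l\geq1/U$, then
\begin{equation}
u(q)-u(q')\leq C\frac{l^2}h\fint_{[q,q']}\fe. \label{segment}
\end{equation}

We distinguish the deformation in the undeformed region, on the front, and away from the observers:
\begin{equation*}
\sigma^{\mathrm{in}}=\sigma1_\cI,\qquad\sigma^{\mathrm{fr}}=\sigma1_{\cN\setminus\cI},\qquad\sigma^{\mathrm{out}}=\sigma1_{\cN^c}.
\end{equation*}
Put $\phi=\min(1,U/K)$. By (\ref{charge2}), this is the density of live particles which the front requires. Put also $E_*=\vartheta^9\phi L^{4/5}$, which is comparable to $UE/\vartheta$ up to logarithms. Then $\iint_{I\times\cB}\sigma^{\mathrm{fr}}\geq\cV/2$, and over $I\times\cB^+$
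\begin{equation}
\begin{gathered}
\iint\sigma\lesssim\cV,\qquad\iint\fe\lesssim E_*\cV,\qquad\iint\sigma^{\mathrm{out}}\lesssim\frac\cV L,\qquad\iint\sigma^{\mathrm{in}}\lesssim\frac{K^{-\delta}}U\cV,\\
\iint\bar f\lesssim L^2E\cV,\qquad\iint\frac{\bar\fw}U\ll\cV.
\end{gathered}\label{budget}
\end{equation}

We speak of the \emph{sparse case} if $\phi\leq K^{-9/20}$, and of the \emph{dense case} otherwise. Define
\begin{equation*}
\tau=\vartheta^{-1}\quad\text{(sparse case)},\qquad\tau=\min\big(L^{-7/10}\phi^{-1/2},\,L^{-4/5}\phi^{-3/5}\big)\quad\text{(dense case)}.
\end{equation*}
In both cases
\begin{equation}
1\leq\tau U\lesssim K,\qquad\frac1{L\tau}+E_*\tau+\frac{E_*}L\ll1. \label{num0}
\end{equation}

\paragraph{Cells.}
Let $\cQ_r=[-r\tau,r\tau]\times[-r,r]^{d-1}$ and $\cQ_*=\cQ_{30d}$. A \emph{cell} is a translate $\cc+\cQ_*$, and inside it we take coordinates relative to $\cc$. Let $(u_j,v_j)$ be the mean of $\bar b$ over $[-\tau,\tau]\times[-1,1]^{d-2}\times[j,j+1]$. Cells move with the fluid above them, according to the volume-preserving equation
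\begin{equation*}
\dot\cc=(u_6,v_6).
\end{equation*}
We measure speed relative to the cell by $\Delta(q)=|u(q)-u_6|/\tau+|v(q)-v_6|$, and we put $\cE(t)=\int_{\cc+\cQ_*}\fe$.

Write $\x=(x,z)$. The \emph{$l$-window} at $\x$ is the set $\x+[-l,l]\times[-1,1]^{d-2}$. Let $u_j(\x)$ and $v_j(\x)$ be the means over $\{\x\}\times[j,j+1]$. Average (\ref{segment}), and the last bound in (\ref{entries}), over segments from this column to the boxes defining $u_j$ and $v_j$. For $v$ we use horizontal segments. We obtain a function $\cR\geq0$ on the base of $\cQ_3$ such that
\begin{equation*}
u_{j-2}(\x)-\tau\cR(\x)\leq u_j\leq u_{j+2}(\x)+\tau\cR(\x),\qquad|v_j(\x)-v_j|\leq\cR(\x),\qquad|j|\leq10.
\end{equation*}
For $1/U\leq l\leq\tau$, the mean of $\cR$ over any $l$-window in the base of $\cQ_3$ is $\lesssim\cE$. Indeed, $\cR$ is $C\tau$ times a sum of means of $\fe$ over segments. When $\x$ is uniform in the window, the point at parameter $s\in[0,1]$ on such a segment has density at most $C/\max(s\tau,l)$.

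It follows that, for $q=(\x,y)\in\cQ_3$ and $j\in\{6,7\}$, with integrals along the column of $q$,
\begin{align}
|u(q)-u_j|&\leq C\int_y^{10}\sigma+\tau\cR(\x), & |v(q)-v_6|&\leq C\int_y^7\sqrt{\sigma\fe}+\cR(\x), \label{up}\\
u(q)-u_{-8}&\leq C\int_{-10}^y\sigma+\tau\cR(\x), & |v(q)-v_{-7}|&\leq C\int_{-7}^y\sqrt{\sigma\fe}+\cR(\x). \label{down}
\end{align}

\paragraph{Passages.}
Let $\mathcal{L}(t)$ be the open $K^2$-neighbourhood of $\partial\cI(t)$. Consider either a cell centre or a curve $Y_p$. Divide the time in $I$ which it spends in $\mathcal{L}$ into maximal intervals, and cut these again each time the length travelled reaches $H$. The pieces during which the curve comes within $H$ of $\cB$ are called \emph{passages}. A passage is \emph{regular} if it begins with the curve entering $\mathcal{L}$.

The set $\mathcal{L}$ meets each vertical line in length at most $CK^2$. In the previous units, this gives $|\mathcal{L}\cap\cB^+|\leq CK^2X^{d-1}$ and, by (\ref{speed}),
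\begin{equation*}
\iint_{\mathcal{L}\cap\cB^+}|\bar b|\leq CK^2\iint_{J\times B_*}\big(\bar\mu+|\bar b|/X\big)\lesssim K^3X^d.
\end{equation*}
The same holds for the velocity of the cells, which is an average of $\bar b$ over distances $\lesssim K$. An irregular passage either starts at the beginning of $I$, or follows a path of length $H$ in $\mathcal{L}\cap\cB^+$. So, counted with multiplicity,
\begin{equation}
\text{the irregular passages have total measure at most }K^{-20}\cV. \label{irregular}
\end{equation}

A particle could fall far behind its cell by sheltering in a hollow of $\cI$ while the fluid slides over it. The next lemma shows that few particles do so. In the dense case put
\begin{equation*}
\ell=\frac1{\vartheta L},\qquad\lambda=L^{-4/5},\qquad\rho=\vartheta\min(1,\phi\tau L).
\end{equation*}
Separating the cases $\phi\leq1/L$ and $\phi\geq1/L$, one checks that
\begin{equation}
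\begin{gathered}
\frac1U\ll\frac1L\leq\ell\leq\lambda\leq\tau\sqrt\phi\leq L^{-7/10},\qquad\rho\tau\geq\vartheta\lambda,\\
\max(\rho,\tau)\geq\vartheta L^{-1/5},\qquad\phi\max(\rho,\tau)\geq\vartheta\sqrt\phi\,L^{-7/10}\gtrsim\vartheta K^{-0.355}.
\end{gathered}\label{num1}
\end{equation}

\begin{lemma}\label{Lhollow}
In the dense case we can discard further particles, preserving (\ref{budget}), so that the following holds. For each live $p$, and each time at which $Y_p=(\x_p,y_p)$ is within $H$ of $\cB$, there is a probability measure $\pi_{p,t}$ on the $\ell$-window at $\x_p$. Its density is at most twice the uniform one, and
\begin{equation*}
\int dt\int d\pi_{p,t}(\x)\int_{y_p+4\rho}^{y_p+19}\sigma^{\mathrm{fr}}(t,\x,y)\,dy\leq C\vartheta\tau.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\mathsf{k}(x,z,y)=\ell^{-1}\chi(x/\ell,z)\psi(y)$. Here $\chi$ is a cutoff equal to $1$ on $[-2,2]^{d-1}$. The cutoff $\psi$ is supported in $[\rho,21]$, equals $1$ on $[2\rho,20]$, and satisfies $|\psi'(y)|\leq C/y$. The quantity
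\begin{equation*}
\Theta_p(t)=\int\omega(t,q)\,\mathsf{k}(q-Y_p(t))\,dq
\end{equation*}
measures how much undeformed fluid lies above the particle. It vanishes when $Y_p\notin\mathcal{L}$, and at the start of a regular passage. By Proposition \ref{Pmodel}(iii), the increment of $\Theta_p+\int\mathsf{k}(\cdot-Y_p)\,d\mathfrak{d}$ is at most $\int F(Y_p)\,dt$, up to a total error $C\eta^2/\ell$, where
\begin{equation*}
F(q)=\int\Big(\bar f(q')\,\mathsf{k}(q'-q)+1_\cI(q')\big|(\bar b(q')-\bar b(q))\cdot\nabla\mathsf{k}(q'-q)\big|\Big)dq'.
\end{equation*}

Fix the offset $q'-q$, with vertical component $h\in[\rho,21]$, and suppose that $q'\in\cI$. To estimate $v(q')-v(q)$, go down from $q'$ by $h$ inside $\cI$, and then horizontally to $q$. To estimate $u(q')-u(q)$, use (\ref{segment}) for the pairs $(q,q')$ and $(q'-2h\e,q)$, and integrate $u_y$ from $q'-2h\e$ to $q'$ inside $\cI$. Now integrate over $t\in I$ and over $q$ within $2H$ of $\cB$. By (\ref{budget}),
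\begin{equation*}
\iint1_\cI(q')|v(q')-v(q)|\lesssim\big(h\sqrt E+\ell E_*\big)\cV,\qquad\iint1_\cI(q')|u(q')-u(q)|\lesssim\Big(\frac hU+\frac{\ell^2E_*}h\Big)\cV.
\end{equation*}
In $F$ these two terms carry the weights $C/h$ and $C/\ell$ respectively. Hence
\begin{equation*}
\iint F\lesssim\Big(\ell E_*+L^2E+\sqrt E+\frac1{U\ell}\Big)\cV\lesssim\vartheta^2\phi\max(\rho,\tau)\,\cV.
\end{equation*}
For the last step we used (\ref{num1}): the first term equals $\vartheta^8\phi L^{-1/5}$, and the other three are $\lesssim K^{-0.364}$ because $d\geq3$.

Discard the particles which have an irregular passage, and those for which $\int F(Y_p)\,dt\geq\vartheta\max(\rho,\tau)$ over their passages. Their measure is $\lesssim\vartheta\phi\cV$, so (\ref{budget}) is preserved. For the other particles, both $\sup\Theta_p$ and the sum of $\int\mathsf{k}(\cdot-Y_p)\,d\mathfrak{d}$ over the passages are at most $C\vartheta\max(\rho,\tau)$.

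If $\tau\geq\rho$, take $\pi_{p,t}$ uniform and use Proposition \ref{Pmodel}(iii). Times outside the passages contribute nothing, since $\sigma^{\mathrm{fr}}$ is supported within $30\eta$ of $\partial\cI$.

If $\tau<\rho$, then $\Theta_p\leq C\vartheta\rho$. So at least half of the columns in the window contain a point with $\omega<1$ at a height in $[y_p+2\rho,y_p+3\rho]$. Take $\pi_{p,t}$ uniform on these columns. By Proposition \ref{Pmodel}(ii), the integral in the statement then vanishes.
\end{proof}

For a passage of a cell, and a function $\psi\geq0$, write
\begin{equation*}
m=\frac1\tau\iint_{\cc+\cQ_1}\sigma^{\mathrm{fr}},\qquad[\psi]=\frac1\tau\iint_{\cc+\cQ_*}\psi,
\end{equation*}
where time runs over the passage. In particular $\int\cE\,dt=\tau[\fe]$.

\begin{lemma}\label{Lcell}
There is a passage of a cell with $0<m\leq C$ and
\begin{equation}
[\sigma]\lesssim m,\qquad[\fe]\lesssim E_*m,\qquad[\sigma^{\mathrm{out}}]\lesssim m/L,\qquad[\sigma^{\mathrm{in}}]\lesssim m/U, \label{cell}
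\end{equation}
at the start of which the cell contains no $Y_p$. The set $\mathcal{P}$ of live $p$ for which $Y_p$ visits $\cc+\cQ_{3/2}$ during this passage satisfies
\begin{equation}
|\mathcal{P}|\geq c\,\phi\tau m. \label{demand}
\end{equation}
\end{lemma}

\begin{proof}
By the \emph{total} of a quantity we mean its sum over passages, integrated over cells. Since the cell flow preserves volume, the total of $m$ is at least $c\cV$, and the total of $[\psi]$ is at most $C\iint_{I\times\cB^+}\psi$.

Let $\varphi$ be a cutoff between $\cQ_{3/2}$ and $\cQ_2$, and put $W=\tau^{-1}\int(1-\omega)\varphi(\cdot-\cc)$. Proposition \ref{Pmodel}(iii) gives
\begin{equation}
m\leq C(W_{\mathrm{end}}-W_{\mathrm{start}})+C\mathcal{F},\qquad\mathcal{F}=[\bar f]+\big[(1-\omega)\Delta1_{\cc+\cQ_2}\big]. \label{volume}
\end{equation}
The column above a point with $\omega<1$ avoids $\cN$, except for its first $30\eta$. So (\ref{up}) yields
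\begin{equation*}
\mathcal{F}\lesssim[\bar f]+\frac1\tau\big[\sigma^{\mathrm{out}}+\eta\sigma\big]+\big[\sqrt{\sigma^{\mathrm{out}}\fe}+\eta\sqrt{\sigma\fe}\big]+\tau[\fe].
\end{equation*}
By (\ref{budget}) and (\ref{num0}), the total of $\mathcal{F}$ is $\ll\cV$. Since $W$ is bounded, (\ref{volume}) and (\ref{irregular}) show that irregular passages contribute $\ll\cV$ to the total of $m$. We can therefore choose a regular passage with $m>0$ which satisfies (\ref{cell}), together with $\mathcal{F}\ll m$ and $[\bar\fw/U]\ll m$. Then (\ref{volume}) gives $m\leq C$.

As the passage begins, and before any jump of $\cI$ at that instant, the cell lies entirely inside $\cI$ or entirely outside it. In the second case $W_{\mathrm{start}}$ has its largest possible value, so (\ref{volume}) would give $m\leq C\mathcal{F}$, which is false. Thus the cell starts inside $\cI$, and it contains no $Y_p$. Finally, integrate (\ref{charge2}) over $\cc+\cQ_1$. This gives $U\tau m/2\leq CK|\mathcal{P}|$, and (\ref{demand}) follows.
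\end{proof}

The lemma states how many particles the cell needs. We now show that it cannot receive them.

\begin{proposition}\label{Psupply}
For the passage in Lemma \ref{Lcell}, $|\mathcal{P}|\ll\phi\tau m$.
\end{proposition}

\begin{proof}
\emph{Sparse case.} Replace the coordinate $x$ by $x/\tau$. One entry of the velocity gradient becomes $u_y/\tau$, and by (\ref{entries}) all the others are at most $C(\sqrt{\sigma\fe}+\tau\fe)$. Let $P$ be the unit matrix which selects the first entry. The excess with respect to $P$ is at most $C\tau\fe$. To see this, note that $u_y\geq c\sigma$ if $\sigma\geq C\tau^2\fe$, and that otherwise every entry is at most $C\tau\fe$.

The ball of radius $10d$ about $\cc$ satisfies (\ref{quiet}), since $[\sigma]/\tau+\tau[\fe]\ll1$. Lemma \ref{Lentry} now gives
\begin{equation*}
|\mathcal{P}|\lesssim\tau(E_*\tau m)^\beta\lesssim\phi^{\beta-1}L^{4\beta/5}\cdot\phi\tau m\ll\phi\tau m,
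\end{equation*}
by the second condition in (\ref{beta}).

\emph{Dense case.} Let $q=(\x,y)=Y_p(t)$ lie in $\cc+\cQ_2$. Since $q\notin\cI$, we have $\sigma=\sigma^{\mathrm{out}}$ on the column above $q$, except for its first $30\eta$. We shall bound $\Delta(q)$ by terms of two kinds. The terms $\Upsilon_i$ have small time integral for every particle. The terms $G_i$ are functions of $(t,q)$ with small space-time integral, and we set them equal to zero outside $(\cc+\cQ_2)\setminus\cI$.

We begin with $u$. Let $q'$ lie in the $\ell$-window at $\x$, at height $y+4\rho$. Apply (\ref{segment}) to $(q,q')$ and to $(q',q+8\rho\e)$. This gives
\begin{equation*}
|u(q)-u(q')|\leq C\int_y^{y+8\rho}\sigma(\x,\cdot)+\frac{C\ell^2}\rho\Big(\fint_{[q,q']}\fe+\fint_{[q',q+8\rho\e]}\fe\Big).
\end{equation*}
Let $\tau G_1(q)$ be the mean of the right side over the window. Apply (\ref{up}) at $q'$, and average with respect to $\pi_{p,t}$. For $j\in\{6,7\}$ we obtain
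\begin{equation}
\frac{|u(q)-u_j|}\tau\lesssim G_1(q)+\Upsilon_1, \label{horizontal}
\end{equation}
where
\begin{equation*}
\Upsilon_1=\frac1\tau\int d\pi_{p,t}\int_{y+4\rho}^{y+19}\sigma^{\mathrm{fr}}+\frac1{\tau\ell}\int_{\cc+\cQ_*}\big(\sigma^{\mathrm{out}}+\sigma^{\mathrm{in}}\big)+\cE.
\end{equation*}
By Lemma \ref{Lhollow}, (\ref{cell}), (\ref{num0}) and (\ref{num1}),
\begin{equation*}
\int\Upsilon_1\,dt\lesssim\vartheta+\frac1{\ell L}+E_*\tau\ll1,\qquad[G_1]\lesssim\frac m\tau\Big(\eta+\frac\rho L+\frac{\ell^2E_*}\rho\Big)\ll\phi m.
\end{equation*}

We turn to $v$. Put $h=\lambda/\tau\leq\sqrt\phi$, and let $q'=(\x',y+h)$ with $\x'$ in the $\lambda$-window at $\x$. Let $G_2(q)$ be the mean over $\x'$ of
\begin{equation*}
\int_y^{y+h}\sqrt{\sigma\fe}\,(\x,\cdot)+\lambda\fint_{[q+h\e,q']}\fe+\int_{y+h}^{y+h+30\eta}\sqrt{\sigma\fe}\,(\x',\cdot)+\lambda\fint_{[q,q']}\fe.
\end{equation*}
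The first two terms control $|v(q)-v(q')|$.

If $q'\notin\cI$, then (\ref{up}) controls $|v(q')-v_6|$ by the third term, the integral of $\sqrt{\sigma^{\mathrm{out}}\fe}$ over the column of $q'$, and $\cR(\x')$.

If $q'\in\cI$, then (\ref{down}) controls $|v(q')-v_{-7}|$ by the integral of $\sqrt{\sigma^{\mathrm{in}}\fe}$ over that column and $\cR(\x')$. In this case we must also compare $v_{-7}$ with $v_6$. We integrate $|v_y|\leq C(\sigma/\tau+\tau\fe)$ between the two boxes, and use the first bound in (\ref{entries}). This gives
\begin{equation*}
|v_6-v_{-7}|\leq C\,\frac{u_7-u_{-8}}\tau+C\cE.
\end{equation*}
By (\ref{segment}) and (\ref{down}), and since $\lambda^2/h=\lambda\tau$,
\begin{equation*}
u_7-u_{-8}\leq|u_7-u(q)|+C\lambda\tau\fint_{[q,q']}\fe+C\int_{-10}^{y+h}\sigma^{\mathrm{in}}(\x',\cdot)+\tau\cR(\x').
\end{equation*}

Averaging over $\x'$ and using (\ref{horizontal}), we arrive at
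\begin{equation}
\Delta(q)\lesssim G_1(q)+G_2(q)+\Upsilon_1+\Upsilon_2,\qquad\Upsilon_2=\frac1\lambda\int_{\cc+\cQ_*}\Big(\sqrt{(\sigma^{\mathrm{out}}+\sigma^{\mathrm{in}})\fe}+\frac{\sigma^{\mathrm{in}}}\tau\Big). \label{relative}
\end{equation}
Since $\sqrt{E_*/L}=\vartheta^{9/2}\sqrt\phi\,L^{-1/10}$, the bounds (\ref{cell}) and (\ref{num1}) give
\begin{equation*}
\int\Upsilon_2\,dt\lesssim\frac\tau\lambda\sqrt{\frac{E_*}L}+\frac1{\lambda U}\ll1,\qquad[G_2]\lesssim m\Big(h\sqrt{\frac{E_*}L}+\lambda E_*+\eta\sqrt{E_*}\Big)\ll\phi m.
\end{equation*}

For $p\in\mathcal{P}$, the curve $Y_p$ runs from the boundary of $\cc+\cQ_2$ to $\cc+\cQ_{3/2}$. On the way, $\int\Delta(Y_p)\,dt\geq1/3$. By (\ref{relative}), this forces $\int(G_1+G_2)(Y_p)\,dt\gtrsim1$. Integrating over $\mathcal{P}$, we conclude that $|\mathcal{P}|\lesssim\tau[G_1+G_2]\ll\phi\tau m$.
\end{proof}

We can now state and prove the main result.

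\begin{theorem}\label{Tmain}
Let $d\geq3$, $0<\kappa<1/2$ and $\delta>0$. There is a constant $C=C(d,\kappa,\delta)$ with the following property. Assume that
\begin{enumerate}
\item $b$ is a smooth divergence-free vector field on $[0,1]\times\T^d$, with flow $\Phi$;
\item $\Phi_1(A)$ is $(\varepsilon,\kappa)$-mixed.
\end{enumerate}
Then
\begin{equation*}
\log\frac1\varepsilon\leq C\Big(1+\int_0^1\!\!\int_{\T^d}|Db|\Big)^{2-\frac4{9d}+\delta}.
\end{equation*}
\end{theorem}

\begin{proof}
We may assume that $\delta<1/(100d)$. Proposition \ref{Psupply} contradicts (\ref{demand}) when $K$ is large. So there is $K_0=K_0(d,\kappa,\delta)$ such that Condition \ref{Cond} fails for every $K\geq K_0$. Taking $K=K_0+\mathcal{C}(b)$, we obtain $\log(1/\varepsilon)<K/E=K^{2-\frac4{9d}+\delta}$.
\end{proof}

\section{Application to $BV$ vector fields\label{Appl}}

Let $d\geq3$, let $b\in L^1([0,1];BV(\T^d))$ be divergence-free, and let $\varrho$ be the solution in Theorem \ref{Ambrosio} with initial datum $1_A$. Theorem \ref{Tmain} remains valid in this setting, with $\mathcal{C}(b)=\int_0^1|Db_t|(\T^d)\,dt$.

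To see this, mollify $b$ in space and time, which does not increase the cost. By uniqueness, the corresponding solutions converge weakly to $\varrho$ at time $1$. By conservation of the $L^2$ norm, they converge strongly. So $\varrho(1)$ is the indicator of a set. If this set is $(\varepsilon,\kappa)$-mixed, the approximating sets are eventually $(\varepsilon,\kappa/2)$-mixed, and the theorem applies to them.

We first record the result in Bressan's formulation.

\begin{corollary}\label{Cgeo}
Let $\alpha<9d/(18d-4)$ and $0<\kappa<1/2$. There are $c,\varepsilon_0>0$, depending only on $d,\alpha,\kappa$, with the following property. If $\varepsilon<\varepsilon_0$, and the mean of $\varrho(1)$ over every ball of radius $\varepsilon$ lies in $[\kappa,1-\kappa]$, then
\begin{equation*}
\int_0^1|Db_t|(\T^d)\,dt\geq c\,|\log\varepsilon|^\alpha.
\end{equation*}
\end{corollary}

\begin{proof}
For $r\geq2\varepsilon$, average the hypothesis over the balls of radius $\varepsilon$ contained in a ball of radius $r$. This shows that the set $\{\varrho(1)=1\}$ is $(2\varepsilon,2^{-d}\kappa)$-mixed.
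\end{proof}

The same exponent governs mixing in the negative Sobolev norm.

\begin{corollary}\label{Csob}
For every $\delta>0$ there is $C=C(d,\delta)$ such that
\begin{equation*}
\big\|\varrho(1)-\tfrac12\big\|_{H^{-1}}\geq\exp\Big(-C\big(1+\mathcal{C}(b)\big)^{2-\frac4{9d}+\delta}\Big).
\end{equation*}
\end{corollary}

\begin{proof}
Let $\varepsilon$ denote the left side. The Fourier transform of the normalized indicator of a ball of radius $r$ is at most $C/(r|\xi|)$ in modulus. So the averages of $\varrho(1)-\frac12$ over balls of radius $r$ have $L^2$ norm at most $C\varepsilon/r$. By Chebyshev's inequality, $\{\varrho(1)=1\}$ is $(C'\varepsilon,1/4)$-mixed.
\end{proof}

\begin{remark}
The cost is unchanged when time is rescaled. If $d=3$ and $|Db_t|(\T^3)\leq1$ for all $t\geq0$, both the geometric mixing scale and the $H^{-1}$ norm at time $t\geq1$ are therefore at least $\exp(-Ct^{50/27+\delta})$. A planar field may be regarded as a field on $\T^3$, so the three-dimensional estimates also hold on $\T^2$.
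\end{remark}

\end{document}
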